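\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{ex}{Example}
\def\QED{\mbox{\rule[0pt]{1.5ex}{1.5ex}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\HK}{\mathcal{HK}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Imag}{Im}

\begin{document}
\title{On the Suboptimality of Finite-Letter Han--Kobayashi Coding\\ in Gaussian Interference Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the sum capacity of an open set of two-user, single-antenna Gaussian interference channels with two subcarriers. On each of these channels, no finite-letter extension of the Han--Kobayashi (HK) scheme attains it, whatever the input distributions, auxiliary variables and power control. The sum capacity is approached instead by codes whose symbols are large random Hermitian matrices with non-semicircular spectra. The same inputs apply to the scalar channel with weak interference: there are fixed transmit powers at which the number of letters that the HK scheme needs grows without bound as one cross gain increases to one. The proofs rest on Cram\'er's theorem, that independent summands of a Gaussian are Gaussian. It constrains the inputs in every finite dimension, but it is false in free probability.
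\end{abstract}

\section{Introduction}

Most of what is known about the capacity of Gaussian interference networks is achieved with Gaussian codebooks. For two users, the rate-splitting scheme of Han and Kobayashi (HK) \cite{HK} with Gaussian inputs is within one bit of the capacity region \cite{ETW}. For $K$ users, Geng, Naderializadeh, Avestimehr and Jafar \cite{GNAJ} found a broad regime in which power control and treating interference as noise are within a constant gap. They closed by asking when the richer family of Gaussian superposition codes is optimal. For two users and exact capacity, this is the long-standing question of whether the HK scheme is optimal.

The answer is yes under strong interference \cite{HK,Sato}, for the sum rate under noisy or mixed interference \cite{MK,SKC,AV}, and at the corner points \cite{PW}. For some discrete channels, two-letter coding beats the single-letter HK region \cite{NXY}. For the scalar Gaussian channel, the published evidence has favored optimality. Nair and Ng \cite{NN} proved that correlated Gaussian inputs over several letters give no gain. Non-Gaussian perturbations do help when the power is held constant \cite{AZ,Liu}, and Liu \cite{Liu} used them to disprove a conjecture of \cite{CNNW}. He also showed, however, that the Gaussian optimizers for the Z-channel are stable against these perturbations once power control is allowed.

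The $d$-letter HK regions exhaust the capacity region as $d\to\infty$ \cite{Ahlswede}. So even if Gaussian inputs or a single letter were insufficient, one could hope that some finite $d$ describes the capacity of any given Gaussian channel. We show that this is not so. In words:

\emph{There are two-user Gaussian interference channels whose sum capacity has a closed form, is approached by random-matrix inputs, and exceeds the sum rate of the $d$-letter HK scheme for every $d$.}

These channels have two subcarriers and form an open set (Theorem \ref{th1}). For the scalar channel with weak interference, we show that no single $d$ suffices even at fixed powers (Theorem \ref{th2}). In particular, the HK region with arbitrary inputs is not the capacity region of the scalar Gaussian interference channel. This contradicts the claim of \cite{Khandani}.

The proof has three steps. First, we construct a signal and a noise, both large random matrices, that carry more information than a white Gaussian signal can carry through any noise of the same Fisher information. Second, we use them as one user's input and the other user's private layer, and add a common layer that makes the total signal at one receiver asymptotically Gaussian. Third, we show that in a fixed dimension the same Gaussianity forces the inputs themselves to be Gaussian, which rules out the gain.

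Two earlier ideas are essential. The pair in the first step is a free-probability version of Liu's third-order perturbation \cite{Liu}; he also isolated the trade-off between entropy growth and Fisher information, and noted its link to Cram\'er's theorem. The cancellation in the second step uses the discovery of Bercovici and Voiculescu \cite{BV} that the semicircle law has non-semicircular free factors. What we add is the use of such factors as channel inputs, a regime in which power control cannot imitate them, and converses that cover all finite-letter inputs.

\section{System Model and Preliminaries}

All signals are real, logarithms are natural, and $Z$ and $G$, with any index, denote independent standard Gaussian vectors. The scalar channel is
\begin{equation}\label{ch1}
Y_1=X_1+aX_2+Z_1,\qquad Y_2=bX_1+X_2+Z_2,
\end{equation}
with average power constraints $P_1$ and $P_2$. The two-subcarrier channel consists of (\ref{ch1}) together with
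\begin{equation}\label{ch2}
Y_1'=g_{11}X_1'+g_{12}X_2'+Z_1',\qquad Y_2'=g_{21}X_1'+g_{22}X_2'+Z_2',
\end{equation}
where $X_1'$ and $X_2'$ each have a separate average power constraint of one. We write $\bX_i=(X_i,X_i')$ and $\bY_i=(Y_i,Y_i')$. One use of a complex channel with real gains is two uses of the real channel, so both theorems also hold in the complex model of \cite{GNAJ} with zero phases.

\subsection{Finite-Letter Han--Kobayashi Regions}

A $d$-letter input distribution has the form $p(q)p(u_1,x_1|q)p(u_2,x_2|q)$, where $X_i\in\R^d$, $\E|X_i|^2\le dP_i$, and $Q,U_1,U_2$ are arbitrary. The region $\HK_d$ is the closure of the set of rate pairs that satisfy, for some such distribution,
\begin{align}
dR_1&\le I(X_1;Y_1|U_2,Q),\tag{H1}\\
dR_2&\le I(X_2;Y_2|U_1,Q),\tag{H2}\\
d(R_1+R_2)&\le I(X_1,U_2;Y_1|Q)+I(X_2;Y_2|U_1,U_2,Q),\tag{H3}\\
d(R_1+R_2)&\le I(X_2,U_1;Y_2|Q)+I(X_1;Y_1|U_1,U_2,Q),\tag{H4}\\
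d(R_1+R_2)&\le I(X_1,U_2;Y_1|U_1,Q)+I(X_2,U_1;Y_2|U_2,Q),\tag{H5}\\
d(2R_1+R_2)&\le I(X_1,U_2;Y_1|Q)+I(X_1;Y_1|U_1,U_2,Q)+I(X_2,U_1;Y_2|U_2,Q),\tag{H6}\\
d(R_1+2R_2)&\le I(X_2,U_1;Y_2|Q)+I(X_2;Y_2|U_1,U_2,Q)+I(X_1,U_2;Y_1|U_1,Q).\tag{H7}
\end{align}
This is the HK region of $d$ channel uses in the form of \cite{CMG}, and it is achievable. For two subcarriers, replace $X_i,Y_i$ by $\bX_i,\bY_i$. Subtracting $\E[X_i|Q]$ changes no mutual information and does not increase power, so we always take $\E[X_i|Q]=0$.

Let $S_1$ and $S_2$ be the right sides of (H3) and (H4). If $Q$ is constant and $U_2=X_2$, the chain rule turns the right sides of (H1), (H5), (H6) and (H7) into, respectively,
\begin{equation}\label{common}
\begin{gathered}
S_1-I(X_2;Y_1),\qquad S_2+I(X_2;Y_1|U_1)-I(X_2;Y_2),\\
S_1+S_2-I(X_2;Y_2),\qquad S_2+I(X_2;Y_1|U_1).
\end{gathered}
\end{equation}

\subsection{Entropy and Fisher Information}

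Let $\bJ$ be the Fisher information matrix, $J=\tr\bJ$, and let $\W$ be the quadratic Wasserstein distance between laws. We use the following standard facts. Adding an independent vector does not increase $\bJ$, and the Fisher information of an orthogonal projection $\Pi V$ is at most $\tr(\Pi\bJ(V))$. De Bruijn's identity reads $\frac{d}{dt}h(V+\sqrt tZ)=\frac12J(V+\sqrt tZ)$. The HWI inequality \cite{OV}, in the Euclidean case, states that for vectors with finite second moments,
\begin{equation}\label{hwi}
h(B)-h(A)\le\sqrt{J(A)}\;\W(A,B).
\end{equation}
Wasserstein continuity of entropy was brought to interference channels in \cite{PW}.

\begin{lemma}\label{lem1}
Let $\xi$ and $V$ be independent vectors in $\R^k$ with finite second moments, and let $k\le d$. Then
\[
I(\xi;\xi+V)\le\frac d2\log\Big(1+\frac{J(V)}d\Big)+\sqrt{J(V)}\;\W(\xi,G).
\]
\end{lemma}

\textit{Proof:} Stam's inequality \cite{Stam} gives $J(V+\sqrt tG)\le(1/J(V)+t/k)^{-1}$. Integrating over $t\in[0,1]$ gives $h(V+G)-h(V)\le\frac k2\log(1+J(V)/k)$, which increases with $k$. Now apply (\ref{hwi}) with $A=V+G$ and $B=V+\xi$. \hfill\QED

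\subsection{Random Matrices and Free Convolution}

We identify the $N\times N$ Hermitian matrices, with inner product $\tr(AB)$, with $\R^m$, where $m=N^2$. One matrix thus occupies $m$ channel uses. A sequence of unitarily invariant random matrices $A_N$ has \emph{limit} $\nu$ if the empirical spectral distribution of $A_N/\sqrt N$ tends to $\nu$ in mean square Wasserstein distance.

A compactly supported law $\nu$ is determined by its R-transform. This is the analytic function $\mathcal R$ near zero for which $1/w+\mathcal R(w)$ inverts the Cauchy transform $\int(z-x)^{-1}\nu(dx)$. We write $\mathcal R_A$ for the R-transform of the limit of $A_N$. We need three facts.

\begin{itemize}
\item[(F1)] For independent centered sequences, $\mathcal R_{A+B}=\mathcal R_A+\mathcal R_B$ \cite{Voiculescu,PV,MS}. The cited convergence is weak convergence in probability, and it holds in our sense because the expected second moments also converge. Moreover $\mathcal R_{tA}(w)=t\mathcal R_A(tw)$. The standard Gaussian has the semicircle law as its limit, with $\mathcal R_G(w)=w$.

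\item[(F2)] If $A_N$ and $B_N$ have limits $\nu$ and $\nu'$, then $\limsup\W(A_N,B_N)/\sqrt m\le\W(\nu,\nu')$. To see this, conjugate their ordered eigenvalues by the same Haar unitary.

\item[(F3)] Every centered compactly supported law of variance $v>0$ is the limit of a sequence with $\E A_N=0$ and $|A_N|^2=mv$. Take a diagonal matrix of quantiles, center and rescale it, and conjugate it by a Haar unitary.
\end{itemize}

\section{A Sum Capacity Attained by No Finite-Letter Region}

Let $s_d$ be the largest sum rate in $\HK_d$. Our main result is the following.

\begin{theorem}\label{th1}
There is a nonempty open set of parameters $(a,b,P_1,P_2,g_{11},g_{12},g_{21},g_{22})$ on which the two-subcarrier channel (\ref{ch1})--(\ref{ch2}) has sum capacity
\begin{equation}\label{sumcap}
C_{\rm sum}=\tfrac12\log(1+P_1+a^2P_2)+\tfrac12\log(1+g_{11}^2+g_{12}^2),
\end{equation}
and on which $s_d<C_{\rm sum}$ for every $d\ge1$.
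\end{theorem}

{\it Remark:} The sequence $ds_d$ is superadditive and $\sup_ds_d=C_{\rm sum}$, so $s_d\to C_{\rm sum}$. Hence $s_{2d}>s_d$ for infinitely many $d$, on one and the same channel.

{\it Remark:} The right side of (\ref{sumcap}) is the sum capacity of the multiple access channel seen by receiver 1. Gaussian inputs achieve that multiple access capacity. The theorem says that they cannot do so while also serving receiver 2, although suitable non-Gaussian inputs can, in the limit.

Throughout the proofs we work in the regime
\begin{equation}\label{regime}
b=\tfrac12,\qquad \tfrac12\le a\le\tfrac32,\qquad \sigma:=P_2/P_1\ \text{small},\qquad\sigma^{-5/2}\le P_2\le2\sigma^{-5/2}.
\end{equation}
Constants in $O(\cdot)$ are absolute. In particular, they do not depend on the number of letters. Put $\tilde Y_2=2Y_2=X_1+2X_2+2Z_2$, and
\[
\Sigma_1=1+P_1+a^2P_2,\qquad\Sigma_2=4+P_1+4P_2,\qquad C_i=\tfrac12\log\Sigma_i .
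\]
Note that $\sigma/2\le C_2-C_1=O(\sigma)$. For a $d$-letter input distribution, define the entropy deficits
\[
D_1=dC_1+h(Z)-h(Y_1|Q),\qquad D_2=dC_2+h(Z)-h(\tilde Y_2|Q).
\]
Both are nonnegative. For side information $T$ about transmitter 1, define
\begin{equation}\label{Lambda}
\Lambda(T)=h(X_1+2Z|T,Q)-h(X_1+Z|T,Q)=\frac12\int_1^4J(X_1+\sqrt tZ\,|\,T,Q)\,dt .
\end{equation}
On the first subcarrier, expanding the entropies gives
\begin{equation}\label{S2}
I(X_2,U_1;Y_2|Q)+I(X_1;Y_1|U_1,X_2,Q)=dC_2-D_2-\Lambda(U_1).
\end{equation}

\begin{ex}\label{ex1}
The following family lies at the center of the open set, and its description is meant only as orientation. Take $a>1$ and $g_{11}=g_{22}=0$. The second subcarrier is then a pair of cross links, with capacities
\[
r=\tfrac12\log(1+g_{12}^2),\qquad r'=\tfrac12\log(1+g_{21}^2).
\]
To reach the sum rate $C_1+r$, user 2 must send at rate at least $r$, and the scheme must keep $(D_2+\Lambda)/d$ within the budget
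\[
\eta=r'-r+C_2-C_1 .
\]
We choose $\eta$ of order $1/P_2\asymp\sigma^{5/2}$. The term $\Lambda$ limits the Fisher information of user 1's private layer, which is the noise that user 2 must overcome. With $Y_1$ kept Gaussian, varying the power of $X_2$ costs order $\sigma^2$ in $D_2/d$, which exceeds the budget. Skewing $X_2$ costs order $\sigma^3$, which does not. But in a fixed dimension, $X_2$ cannot be skewed while $Y_1$ stays Gaussian.
\end{ex}

We first construct the skewed inputs, then prove the finite-dimensional rigidity, and then combine the two.

\subsection{A Signal and a Noise with Semicircular Sum}

The existence part of the next lemma is due to Bercovici and Voiculescu \cite{BV}. We also need the distance bound, so a proof is given in Appendix A.

\begin{lemma}\label{lem2}
Let $\psi$ be analytic near the disk $|w|\le2$ and real on the real axis, with $\psi(0)=\psi'(0)=0$ and $|\psi'|\le\frac12$ on the disk. Then $w+\psi(w)$ is the R-transform of a compactly supported law, whose distance $\W$ from the semicircle law is at most $\sup_{|w|\le2}|\psi(w)|$.
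\end{lemma}

Fix $\theta=10^{-3}$, and define
\[
j=\frac1{4(1-\theta^2)},\qquad \iota=\frac12\log\frac54+\frac{\theta^2}6 .
\]
Then
\[
\tfrac12\log(1+j)\le\tfrac12\log\tfrac54+\frac{\theta^2}{10(1-\theta^2)}<\iota .
\]
We may therefore fix absolute constants $j_1,j_2,\rho_1,\rho_2$ with
\begin{equation}\label{consts}
j<j_1<j_2,\qquad\tfrac12\log(1+j_2)<\rho_1<\rho_2<\iota .
\end{equation}
In particular, $j_2<0.26$.

\begin{proposition}\label{prop1}
There are independent, centered, unitarily invariant sequences $\xi$ and $V$, with $\E|\xi|^2=m$ and $\E|V|^2=4m$, such that
\begin{equation}\label{Rxi}
\mathcal R_\xi(w)=w-\frac{8\theta w^2}{1-2\theta w},\qquad \mathcal R_V(w)=4w+\frac{8\theta w^2}{1-2\theta w}.
\end{equation}
They satisfy $J(V)/m\to j$, and $\liminf I(\xi;t\xi+V)/m\ge\iota$ for $t=1$ and for $2\le t\le3$.
\end{proposition}

\textit{Proof:} The sequence $\xi$ exists by Lemma \ref{lem2} and (F3). For $V$, let $n=N/\theta^2$, and let $S$ be a complex Wishart matrix with $n$ degrees of freedom. Its density on the positive definite cone is
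\[
\frac{(\det S)^{n-N}e^{-\tr S}}{(2\pi)^{N(N-1)/2}\prod_{k=1}^N\Gamma(n-k+1)}.
\]
Put $V_0=(S-nI)/\sqrt n$ and $V=2V_0$. Then $\E V_0=0$ and $\E|V_0|^2=m$. The limit of $V_0$ is the standardized Marchenko--Pastur law, with R-transform $w/(1-\theta w)$. This gives (\ref{Rxi}).

The score of $S$ is $(n-N)S^{-1}-I$. The inverse moments are \cite{TV}
\[
\E\tr S^{-1}=\frac N{n-N},\qquad\E\tr S^{-2}=\frac{nN}{(n-N)^3-(n-N)}.
\]
Hence $J(S)\sim N^2/(n-N)$. So $J(V_0)/m\to1/(1-\theta^2)$, and $J(V)/m\to j$.

For the entropy, use $\E\tr S=nN$ and $\E\log\det S=\sum_k(\Gamma'/\Gamma)(n-k+1)$. Stirling's formula gives
\[
\frac{h(S)}m=\frac12\log(2\pi eN)+\int_0^1u\log(\theta^{-2}-1+u)\,du+o(1).
\]
After rescaling,
\begin{equation}\label{hV}
\frac{h(V_0)-h(G)}m\to\int_0^1u\log\big(1-\theta^2(1-u)\big)\,du\le-\frac{\theta^2}6 .
\end{equation}

By (F1), $\mathcal R_{\xi+V}(w)=5w$. By (F2), $\W(\xi+V,\sqrt5G)=o(\sqrt m)$. Since $J(\xi+V)\le J(V)=O(m)$, inequality (\ref{hwi}) gives $h(\xi+V)\ge h(\sqrt5G)-o(m)$. Together with (\ref{hV}), this proves the case $t=1$.

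Finally, Lemma \ref{lem2} and (F2) give $\W(\xi,G)\le0.033\sqrt m$ and $\W(V_0,G)\le0.005\sqrt m$ for large $N$. For $2\le t\le3$, (\ref{hwi}) then yields
\[
\frac{h(t\xi+V)-h(V)}m\ge\frac12\log2-0.51\,(3\cdot0.033+2\cdot0.005)>0.29>\iota .
\]
This completes the proof. \hfill\QED

\medskip
By Lemma \ref{lem1}, a standard Gaussian signal would carry at most $\frac12\log(1+j)<\iota$ per dimension through any noise with this Fisher information.

\subsection{Making the First Receiver Gaussian}

We now use $\xi$ as the input of user 2 and $V$ as the private layer of user 1. The common layer of user 1 removes all non-Gaussianity from $Y_1$.

\begin{proposition}\label{prop2}
Assume (\ref{regime}), and let $c\in[\frac12,2]$. There are $m$-letter inputs for (\ref{ch1}), with $Q$ constant and $U_2=X_2$, such that as $N\to\infty$:
\begin{itemize}
\item[(a)] $D_1/m\to0$ and $\limsup D_2/m=O(\sigma^3)$.
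\item[(b)] $\limsup\Lambda(U_1)/m\le3j/(2c^2P_2)$.
\item[(c)] $I(X_2;Y_1)/m$ and $I(X_2;Y_2)/m$ are $O(\sigma)$.
\item[(d)] If $c=2$, then $\liminf I(X_2;Y_2|U_1)/m\ge\iota-O(1/P_2)$. If $c=a\in[\frac23,1]$, the same bound holds for both $I(X_2;Y_1|U_1)$ and $I(X_2;Y_2|U_1)$.
\end{itemize}
\end{proposition}

\textit{Proof:} Let $f_t(w)=8\theta t^3w^2/(1-2\theta tw)$. Then $\mathcal R_{t\xi}=t^2w-f_t$ and $\mathcal R_{tV}=4t^2w+f_t$. For $t\le2\sqrt\sigma$, both $f_t$ and $f_t'$ are $O(\sigma^{3/2})$ on $|w|\le4$. By Lemma \ref{lem2}, rescaled, and by (F3), there is an independent sequence $U_0$ with
\[
\mathcal R_{U_0}(w)=(\tfrac12-4c^2\sigma)w+f_{a\sqrt\sigma}(w)-f_{c\sqrt\sigma}(w),\qquad|U_0|^2=(\tfrac12-4c^2\sigma)m .
\]
Take
\begin{equation}\label{inputs}
U_1=U_0+G/\sqrt2,\qquad X_1=\sqrt{P_1}\,U_1+c\sqrt{P_2}\,V,\qquad X_2=\sqrt{P_2}\,\xi .
\end{equation}
Both power constraints hold with equality.

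Put $A_t=U_0+\sqrt\sigma(cV+t\xi)$. Then
\[
Y_1=\sqrt{P_1}A_a+\sqrt{P_1/2}\,G+Z_1,\qquad\tilde Y_2=\sqrt{P_1}A_2+\sqrt{P_1/2}\,G+2Z_2 ,
\]
and by (F1),
\[
\mathcal R_{A_t}(w)=(\tfrac12+t^2\sigma)w+f_{a\sqrt\sigma}(w)-f_{t\sqrt\sigma}(w).
\]
Let $\delta_t$ be the distance $\W$ from $A_t$ to the white Gaussian of the same power. By Lemma \ref{lem2} and (F2), $\delta_a^2=o(m)$ and $\limsup\delta_2^2/m=O(\sigma^3)$.

Since the powers are exact, each $D_i$ is the relative entropy from the output to the white Gaussian of the same power. By convexity of relative entropy, $D(A+\sqrt vZ\,\|\,B+\sqrt vZ)\le\W(A,B)^2/(2v)$. Each output contains Gaussian noise of variance at least $P_1/2$. Hence $D_1\le\delta_a^2$ and $D_2\le\delta_2^2$, which is (a).

The same Gaussian noise gives (c). Part (b) follows from (\ref{Lambda}), because the integrand is at most $J(V)/(c^2P_2)$.

For (d), subtract $\sqrt{P_1}U_1$ from the output and rescale. What remains is $t\xi+V+\sqrt vZ$, where $v=O(1/P_2)$ and either $t=1$ or $t=2/a\in[2,3]$. By de Bruijn's identity,
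\[
h(t\xi+V+\sqrt vZ)-h(V+\sqrt vZ)\ge I(\xi;t\xi+V)-\tfrac v2J(V).
\]
Proposition \ref{prop1} now gives (d). \hfill\QED

\subsection{Rigidity in a Fixed Dimension}

For a $d$-letter input distribution, let $\xi_q$ have the law of $X_2/\sqrt{P_2}$ given $Q=q$.

\begin{lemma}\label{lem3}
Assume (\ref{regime}), and fix $d,P_1,P_2$. Consider a sequence of $d$-letter input distributions, with a constant or convergent cross gain $a$, along which $D_1\to0$ and $\limsup D_2\le d/P_2$. Then
\[
\limsup\E\,\W(\xi_Q,G)^2\le8d\sqrt\sigma .
\]
\end{lemma}

\textit{Proof:} Let $D_1(q)$ and $D_2(q)$ be the relative entropies from the conditional laws of $Y_1$ and $\tilde Y_2$ to $\mathcal N(0,\Sigma_1I)$ and $\mathcal N(0,\Sigma_2I)$. The power constraints give $\E D_i(Q)\le D_i$. Let $\phi(x)=\frac12(x-\log(1+x))$. Among laws with a given covariance, the Gaussian minimizes these relative entropies. So $D_i(q)\ge\sum_k\phi(x_k)$, where the numbers $1+x_k$ are the eigenvalues of the conditional output covariance divided by $\Sigma_i$.

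Choose $\delta\to0$ along the sequence so that $D_1/\delta\to0$, and call $q$ typical if $D_1(q)\le\delta$. The atypical set has vanishing probability. Put $\Xi_q=\Cov(\xi_q)$. The eigenvalue bound gives $\tr\Xi_q\le K(1+D_1(q))$, where $K$ is constant along the sequence. Since $\W(\xi_q,G)^2\le2(\tr\Xi_q+d)$, the atypical set contributes $o(1)$ to $\E\,\W(\xi_Q,G)^2$.

Uniformly over typical $q$, we have $\Cov(Y_1|q)=\Sigma_1I+o(1)$. We claim that also
\begin{equation}\label{cramer}
\W\big(\xi_q,\mathcal N(0,\Xi_q)\big)=o(1).
\end{equation}
Take any subsequence of typical values. The conditional laws of $X_1$ and $X_2$ have bounded second moments, so they converge weakly along a further subsequence. By Pinsker's inequality, the corresponding limit of $X_1+aX_2+Z$ is $\mathcal N(0,\Sigma_1I)$. Cram\'er's theorem \cite{Cramer}, applied to each linear functional, shows that both limits are Gaussian. The second moment of $Y_1$ converges to that of its limit, so by Fatou's lemma neither input loses second moment. The convergence therefore holds in $\W$, and (\ref{cramer}) follows.

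It remains to control $\Xi_q$. For typical $q$,
\[
\Cov(\tilde Y_2|q)=\Cov(Y_1|q)+3I+(4-a^2)P_2\Xi_q=\Sigma_2\big(I+\tau(\Xi_q-I)\big)+o(1),
\]
where $\tau=(4-a^2)P_2/\Sigma_2\in[\sigma,\frac12]$. Let $1+y\ge0$ be an eigenvalue of $\Xi_q$. Since $\phi(x)\ge x^2/(4(1+|x|))$,
\[
\big(\sqrt{1+y}-1\big)^2\le\frac{2y^2}{1+|y|}\le\frac{8\phi(\tau y)}{\tau^2}.
\]
Summing over the eigenvalues gives $\W(\mathcal N(0,\Xi_q),G)^2\le8D_2(q)/\sigma^2+o(1)$. Combine this with (\ref{cramer}), average over $q$, and use $1/P_2\le\sigma^{5/2}$. \hfill\QED

\subsection{Proof of Theorem \ref{th1}}

Call a channel a \emph{reference channel} if it satisfies (\ref{regime}) and, with $r,r',\eta$ as in Example \ref{ex1},
\begin{equation}\label{ref}
\tfrac54\le a\le\tfrac32,\qquad g_{11}=g_{22}=0,\qquad\rho_1\le r\le\rho_2,\qquad\frac{3j_1}{8P_2}\le\eta\le\frac{3j_2}{8P_2}.
\end{equation}
Such channels exist, because $r'=r+\eta-(C_2-C_1)$ is positive for small $\sigma$. We prove the theorem for reference channels and then perturb.

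\medskip
(\textbf{Outer bound}) Suppose that $a\ge1$ and $|g_{12}|\ge|g_{22}|$. Given $\bX_1$, the output $\bY_2$ is then a degraded version of $\bY_1$. After decoding its own message, receiver 1 can therefore simulate receiver 2 and decode the other message, as in \cite{Sato}. So the sum capacity is at most the multiple access bound (\ref{sumcap}). For a reference channel, this bound is $C_1+r$.

\medskip
(\textbf{Achievability}) On the first subcarrier, use Proposition \ref{prop2} with $c=2$. On the second, use independent standard Gaussian inputs. Append $X_1'$ to $U_1$, and take $U_2=\bX_2$. By (\ref{S2}) and Proposition \ref{prop2},
\[
\frac{S_1}m\to C_1+r,\qquad
\liminf\frac{S_2}m\ge C_1+r+\frac{3(j_1-j)}{8P_2}-O(\sigma^3).
\]
Also $I(\bX_2;\bY_2)/m=O(\sigma)$ and $I(\bX_2;\bY_1)/m=r+O(\sigma)$, while $\liminf I(\bX_2;\bY_2|U_1)/m\ge\iota-O(1/P_2)$. Recall that $\sigma^3=o(1/P_2)$. For small $\sigma$ and large $N$, it follows that
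\begin{equation}\label{margins}
S_1<S_2,\qquad I(\bX_2;\bY_2)<I(\bX_2;\bY_1)<I(\bX_2;\bY_2|U_1).
\end{equation}
Each of these inequalities has a margin per dimension that stays positive as $N\to\infty$.

Choose $mR_2=I(\bX_2;\bY_1)$ and $m(R_1+R_2)=S_1$. Independence of the users gives $I(\bX_2;\bY_1|U_1)\ge I(\bX_2;\bY_1)$. With this, (\ref{common}) and (\ref{margins}) show that all of (H1)--(H7) hold. Letting $N\to\infty$ proves that the sum capacity is $C_1+r$.

\medskip
(\textbf{Finite-letter converse}) Fix $d$, and suppose that $s_d=C_1+r$. Take a sequence of input distributions and corresponding rate pairs whose sum rate tends to this value. Here $o(1)$ refers to that sequence.

By independence and degradedness, $I(\bX_2;\bY_2|U_1,U_2,Q)\le I(\bX_2;\bY_1|\bX_1,U_2,Q)$. So (H3) gives
\[
d(R_1+R_2)\le I(\bX_1,\bX_2;\bY_1|Q)\le d(C_1+r)-D_1,
\]
and hence $D_1\to0$. Next, (H1) gives $R_1\le\frac12\log(1+P_1)\le C_1$. Therefore
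\begin{equation}\label{R2low}
R_2\ge r-o(1)\ge\rho_1-o(1).
\end{equation}

Put $T=(U_1,Y_2')$. Given $Q$, the pair $(T,\bX_1)$ is independent of $\bX_2$. The two terms of (H4) satisfy
\begin{align*}
I(\bX_2,U_1;\bY_2|Q)&\le I(U_1;Y_2'|Q)+h(Y_2|Q)-h(\tfrac12X_1+Z|T,Q),\\
I(\bX_1;\bY_1|U_1,U_2,Q)&\le I(\bX_1;Y_2'|U_1,Q)+h(X_1+Z|T,Q)-h(Z).
\end{align*}
The second line is obtained by giving $\bX_2$ and $Y_2'$ to receiver 1. The two terms involving $Y_2'$ add up to $I(\bX_1;Y_2'|Q)\le dr'$. So (H4) implies $d(R_1+R_2)\le d(C_2+r')-D_2-\Lambda(T)$, and hence
\begin{equation}\label{budget}
D_2+\Lambda(T)\le d\eta+o(1).
\end{equation}
In particular, Lemma \ref{lem3} applies.

Finally, let $\hat V=(X_1+2Z_2)/(2\sqrt{P_2})$. The integrand in (\ref{Lambda}) is smallest at $t=4$, so
\[
J(\hat V|T,Q)\le4P_2\cdot\tfrac23\Lambda(T)\le dj_2+o(1).
\]
The right side of (H2) equals $I(X_2;Y_2|T,Q)$, and $\tilde Y_2/(2\sqrt{P_2})=X_2/\sqrt{P_2}+\hat V$. Apply Lemma \ref{lem1} for each value of $(T,Q)$. Then average, using the inequalities of Jensen and Cauchy--Schwarz together with Lemma \ref{lem3}. The result is
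\begin{equation}\label{R2up}
R_2\le\tfrac12\log(1+j_2)+2\sigma^{1/4}+o(1).
\end{equation}
By (\ref{consts}), this contradicts (\ref{R2low}) once $\sigma$ is below an absolute constant. That constant does not depend on $d$, so $s_d<C_1+r$ for every $d$.

\medskip
(\textbf{Openness}) Restrict $\sigma$ to $[\sigma_0/2,\sigma_0]$, with $\sigma_0$ small. The reference channels then contain a compact set with nonempty interior in the five parameters $(a,P_1,P_2,g_{12},g_{21})$, and the margins above are uniform on it. Now change $b$, $g_{11}$ and $g_{22}$ by at most $\delta$.

Every conditional output law has Fisher information at most its dimension. So by (\ref{hwi}), each mutual information in (H1)--(H7) and (\ref{margins}) changes by at most $K\delta$ per letter. Here $K$ depends on $\sigma_0$, but not on the inputs or the number of letters.

For small $\delta$, the outer bound still applies and (\ref{margins}) persists. Since $Y_1$ is unchanged and the inputs on the second subcarrier are Gaussian, $S_1/m$ tends to the value (\ref{sumcap}) of the perturbed channel. In the finite-letter converse, the same degradedness argument gives $D_1\to0$ exactly as before. The bounds (\ref{R2low}), (\ref{budget}) and (\ref{R2up}) acquire errors that vanish with $\delta$, uniformly in $d$ after normalization. The contradiction therefore persists as well. \hfill\QED

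\section{The Scalar Channel with Weak Interference}

The second subcarrier served to use up the difference $C_2-C_1$, leaving only a small budget. In the scalar channel with $a<1$, time-sharing can do this instead. The price is that $Y_1$ is forced to be Gaussian only in the limit $a\to1$.

\begin{theorem}\label{th2}
There are powers $P_1,P_2$ with the following property. For every $d\ge1$ there is $a_d<1$ such that, for $b=\frac12$ and every $a\in(a_d,1)$, the region $\HK_d$ of the scalar channel (\ref{ch1}) is strictly smaller than its capacity region.
\end{theorem}

The converse needs one more fact: if two inputs are nearly independent given their noisy sum, then they fluctuate in nearly orthogonal directions. It is proved in Appendix B.

\begin{lemma}\label{lem4}
Let $V_1,V_2\in\R^d$ be independent with finite second moments. Let $t_1,t_2\in(0,2]$, and put $E_i=\E\Cov(V_i\,|\,V_i+\sqrt{t_i}Z_i)$. There is a constant $K_d$, depending only on $d$, such that for every $L\ge1$,
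\[
\tr(E_1E_2)\le K_d\big(e^LI(V_1;V_2\,|\,V_1+V_2+Z)+1/L\big).
\]
\end{lemma}

\textit{Proof of Theorem \ref{th2}:} Fix powers satisfying (\ref{regime}), with $\sigma$ small. Write $a=e^{-\varepsilon}$ and $\ell=\log2$, and define $\beta$ and $\beta'$ by
\[
\ell\beta=C_2-C_1-\frac{3j_2}{2P_2},\qquad\ell\beta'=C_2-C_1-\frac{3j_1}{2P_2}.
\]
Both are positive and $O(\sigma)$. We show that for all small $\varepsilon$, the capacity region contains a pair with
\begin{equation}\label{target}
R_1+R_2>C_1+\varepsilon\beta,\qquad R_2>\rho_1 .
\end{equation}
We then show that for each $d$ and all small enough $\varepsilon$, no $d$-letter input distribution supports such a pair. Since (\ref{target}) is an open condition, this proves the theorem.

\medskip
(\textbf{Achievability}) Let $Q$ choose between two modes. With probability $1-\beta'$, use Proposition \ref{prop2} with $c=a$. With probability $\beta'$, use white Gaussian inputs at full power, with $U_1=X_1$ and $U_2$ constant. In the second mode, the right sides of (H3) and (H4) per letter are
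\[
C_1+\tfrac12\log\frac{1+P_2}{1+a^2P_2}\ge C_1+\varepsilon\Big(1-\frac2{P_2}\Big)\qquad\text{and}\qquad C_2-\ell .
\]
For the mixture, (\ref{S2}) and Proposition \ref{prop2} give
\begin{align*}
\liminf S_1/m&\ge C_1+\varepsilon\beta'(1-2/P_2)>C_1+\varepsilon\beta,\\
\liminf S_2/m&\ge C_1+\frac{3(j_1-j/a^2)}{2P_2}-O(\sigma^3)>C_1+\varepsilon .
\end{align*}
These hold when $\sigma$ is small and then $\varepsilon$ is small. The first uses the fact that $\beta'-\beta$ has order $1/P_2$, while $\beta'/P_2=O(\sigma/P_2)$.

Take $R_2=\rho_2$, and take $R_1+R_2$ slightly above $C_1+\varepsilon\beta$. Then (H3) and (H4) hold for large $N$. In the first mode alone, (\ref{common}) and Proposition \ref{prop2} show that the other five inequalities hold with a margin per letter of at least
\[
\min\{\rho_2,\iota-\rho_2\}-O(\sigma+\varepsilon).
\]
Giving weight $\beta'$ to the second mode lowers each right side by at most $O(\sigma\log(1/\sigma))$ per letter. So all seven inequalities hold.

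\medskip
(\textbf{Converse}) Fix $d$. Suppose that along a sequence $\varepsilon\to0$ there are $d$-letter input distributions supporting (\ref{target}). Here $o(1)$ refers to that sequence. Put $\Lambda=\Lambda(U_1)$, and
\[
\alpha=h(X_2+Z|U_2,Q)-h(aX_2+Z|U_2,Q),\qquad\kappa=I(X_1;X_2|Y_2,U_1,U_2,Q).
\]
We have $I(X_2;Y_2|U_1,U_2,Q)=I(X_2;X_2+Z|U_2,Q)-\kappa$. Also,
\[
I(X_1,U_2;Y_1|U_1,Q)=I(X_2;Y_1|U_1,Q)+I(X_1;Y_1|U_1,X_2,Q)-I(X_2;aX_2+Z|U_2,Q).
\]
With these identities and (\ref{S2}), the inequalities (H3), (H4) and (H7) imply
\begin{align}
d(R_1+R_2)&\le dC_1-D_1+\alpha-\kappa,\label{c1}\\
d(R_1+R_2)&\le dC_2-D_2-\Lambda,\label{c2}\\
d(R_1+2R_2)&\le dC_2+\alpha+I(X_2;Y_1|U_1,Q).\label{c3}
\end{align}

\textit{Step 1: Splitting the space.} For each $q$, let $E_i(t)$ be the mean of $\Cov(X_i\,|\,X_i+\sqrt tZ,U_i,Q)$ given $Q=q$. Then $0\preceq E_i(t)\preceq tI$. The conditional Fisher matrix of $X_i+\sqrt tZ$ is $\bJ_i(t)=I/t-E_i(t)/t^2$. Define
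\[
M_1=\frac1{2\ell}\int_1^4E_1(t)\frac{dt}{t^2},\qquad M_2=\frac1{2\varepsilon}\int_1^{e^{2\varepsilon}}E_2(t)\frac{dt}{t^2}.
\]
These are functions of $q$, with $0\preceq M_i\preceq I$. De Bruijn's identity gives
\[
\Lambda=\ell\,\E\tr(I-M_1),\qquad\alpha=\varepsilon\,\E\tr M_2\le d\varepsilon .
\]
From (\ref{target}) and (\ref{c1}), we obtain $D_1\le d\varepsilon$, $\kappa\le d\varepsilon$ and $\E\tr M_2\ge d\beta$.

Apply Lemma \ref{lem4} to $X_1/2$ and $X_2$, given $(U_1,U_2,Q)$, and average over these variables and over the noise levels. Since $U_1$ and $U_2$ are independent given $Q$,
\[
\E\tr(M_1M_2)\le4K_d(e^L\kappa+1/L)\quad\text{for every }L\ge1.
\]
Hence $\E\tr(M_1M_2)=o(1)$.

Let $A=A(q)$ be the span of the eigenvectors of $M_1$ with eigenvalue at least $\frac12$, and let $B$ be its orthogonal complement. Write $\Pi_A,\Pi_B$ for the projections. Split $\Lambda=\Lambda_A+\Lambda_B$, where
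\[
\Lambda_A=\ell\,\E\tr\big(\Pi_A(I-M_1)\big)=\frac12\int_1^4\E\tr\big(\Pi_A\bJ_1(t)\big)\,dt .
\]
Since $\Pi_A(I-M_1)\preceq M_1$ and $M_2\preceq I$,
\[
\tr M_2\le2\tr(M_1M_2)+\tr\big(\Pi_B(I-M_1)\big).
\]
Thus $\Lambda_B\ge d\ell\beta-o(1)$. On the other hand, (\ref{c2}) gives $D_2+\Lambda\le d(C_2-C_1)$. Therefore
\begin{equation}\label{budget2}
D_2+\Lambda_A\le\frac{3dj_2}{2P_2}+o(1),\qquad\E\dim B\le\frac{2\Lambda_B}\ell=O(d\sigma).
\end{equation}
In particular, Lemma \ref{lem3} applies.

\textit{Step 2: Bounding $R_2$.} Subadditivity of entropy, and the independence of $\Pi_AZ$ and $\Pi_BZ$, give
\begin{align*}
I(X_2;Y_1|U_1,Q)\le{}&\big[h(\Pi_AY_1|U_1,Q)-h(\Pi_A(X_1+Z)|U_1,Q)\big]\\
&+\big[h(\Pi_BY_1|Q)-h(\Pi_BZ|Q)\big].
\end{align*}
Here entropies are taken within the respective subspaces. Let $\bar k=\E\dim B$. By the Gaussian maximum entropy bound and concavity, the second bracket is at most
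\[
\frac{\bar k}2\log\frac{d\Sigma_1}{\bar k}=O\big(d\sigma\log(1/\sigma)\big).
\]

In the first bracket, replace the noise $Z$ by $2Z$. This increases the first entropy, and it increases the second by at most $\Lambda_A$. So the first bracket is at most
\[
\Lambda_A+I\big(\Pi_AX_2;\ \Pi_AX_2/\sqrt{P_2}+\hat V\ \big|\ U_1,Q\big),\qquad\hat V=\frac{\Pi_A(X_1+2Z)}{a\sqrt{P_2}} .
\]
By (\ref{budget2}), $J(\hat V|U_1,Q)\le\frac23P_2\Lambda_A\le dj_2+o(1)$. Projection does not increase the distance $\W$ to the standard Gaussian. So Lemmas \ref{lem1} and \ref{lem3} bound the last mutual information exactly as in (\ref{R2up}).

Finally, subtract $d(R_1+R_2)\ge dC_1$ from (\ref{c3}). We get
\[
R_2\le\tfrac12\log(1+j_2)+O(\sigma^{1/4})+o(1).
\]
By (\ref{consts}), this contradicts $R_2>\rho_1$ once $\sigma$ is below an absolute constant, which again does not depend on $d$. \hfill\QED

\section{Conclusion and Future Directions}

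We found the sum capacity of an open set of two-user Gaussian interference channels with two subcarriers, and proved that it is a supremum that no finite-letter HK region attains. For the scalar channel, we proved that no fixed number of letters suffices, even at fixed powers. In both cases the gain comes from inputs that are far from Gaussian individually, but whose sum is asymptotically Gaussian. This is possible only in unbounded dimension.

The gaps obtained here are extremely small, and we made no attempt to enlarge them. They show which exact characterizations are impossible, and they leave the constant-gap results of \cite{ETW,GNAJ} untouched.

In Theorem \ref{th2}, the channel depends on $d$. We do not know whether one scalar channel defeats every $d$. Our argument also uses both cross links, so it does not decide whether Gaussian HK coding is optimal for the scalar Z-channel. Finally, the inputs (\ref{inputs}) belong to a larger family indexed by spectral distributions. It would be useful to optimize over that family and to learn how large the gain can be at moderate powers.

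\section*{Appendix A: Proof of Lemma \ref{lem2}}

For $s\in[0,1]$, put $K_s(w)=1/w+w+s\psi(w)$. Let $\Omega$ be the half-disk $\{|w|<2,\ \Imag w<0\}$. The function $K_s$ maps the diameter of $\Omega$ into $\R\cup\{\infty\}$. Since $|\Imag\psi(w)|\le\frac12|\Imag w|$, on the open arc we have
\[
\Imag K_s(w)=\tfrac34\Imag w+s\Imag\psi(w)<0 .
\]
By the argument principle, the number of solutions of $K_s(w)=z$ in $\Omega$ is the same for all $z$ in the upper half-plane. For large $z$ there is exactly one, near the simple pole at zero.

Call this solution $F_s(z)$. It is analytic, maps the upper half-plane into $\Omega$, and has a real expansion $1/z+\cdots$ at infinity. It is therefore the Cauchy transform of a probability law $\nu_s$, supported in an interval that does not depend on $s$. The R-transform of $\nu_s$ is $w+s\psi(w)$. Since $F_s$ is bounded, $\nu_s$ has the density $-\Imag F_s(x+i0)/\pi$.

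Let $\Psi$ be the primitive of $\psi$ with $\Psi(0)=0$. Differentiating $K_s(F_s(z))=z$ in $s$ and in $z$ gives
\[
\partial_sF_s=-\psi(F_s)\,\partial_zF_s=-\partial_z\Psi(F_s).
\]
The function $\Psi(F_s(z))$ is bounded and analytic, and it has a real expansion vanishing at infinity. So it is the Cauchy transform of the signed density $-\Imag\Psi(F_s(x+i0))/\pi$. Put $\delta=\sup_{|w|\le2}|\psi(w)|$. Because $|\Imag\Psi(w)|\le\delta|\Imag w|$, this signed measure equals $u_s\nu_s$ for a function $u_s$ with $|u_s|\le\delta$. Hence
\[
\frac d{ds}\int\frac{\nu_s(dx)}{z-x}=\int\frac{u_s(x)\,\nu_s(dx)}{(z-x)^2}.
\]
Expanding at infinity gives $\frac d{ds}\int f\,d\nu_s=\int f'u_s\,d\nu_s$ for all polynomials $f$. By approximation, its integrated form holds for all smooth $f$. So $\nu_s$ solves the continuity equation with a velocity bounded by $\delta$. It follows that $\W(\nu_0,\nu_1)\le\delta$ \cite[Theorem 8.3.1]{AGS}. \hfill\QED

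\section*{Appendix B: Proof of Lemma \ref{lem4}}

Put $Y=V_1+V_2+Z$, $T_i=V_i+\sqrt{t_i}Z_i$, $T=(T_1,T_2)$ and $\kappa=I(V_1;V_2|Y)$. Then
\[
\kappa=I(V_1,T_1;V_2,T_2|Y)\ge I(V_1;V_2|Y,T).
\]
Given $T$, the vectors $V_1$ and $V_2$ are independent, with laws $\pi_1$ and $\pi_2$. Given also $Y=y$, their joint law $\pi$ has density $\varphi(y-v_1-v_2)/p(y)$ with respect to $\pi_1\otimes\pi_2$. Here $\varphi$ is the standard Gaussian density, and $p(y)\le(2\pi)^{-d/2}$ is the conditional density of $Y$ given $T$.

Let $\pi_0$ be the product of the marginals of $\pi$. Consider two independent samples $(v_1,v_2)$ and $(v_1',v_2')$, and the map that exchanges $v_2$ with $v_2'$. This map preserves $\pi_0\otimes\pi_0$. The squared Hellinger distance $\int(\sqrt f-\sqrt g)^2$ is at most the relative entropy. By the triangle inequality, the squared Hellinger distance between $\pi\otimes\pi$ and its image under the exchange is therefore at most $8D(\pi\|\pi_0)$.

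Multiply this bound by $p(y)$, use $1/p(y)\ge(2\pi)^{d/2}$, integrate over $y$, and average over $T$. The Gaussian integral gives
\[
8\kappa\ge2^{-d/2}\,\E\Big(e^{-|\Delta_1+\Delta_2|^2/8}-e^{-|\Delta_1-\Delta_2|^2/8}\Big)^2 .
\]
Here $\Delta_i=V_i-V_i'$, where $V_i'$ is a conditionally independent copy of $V_i$ given $T_i$. The vectors $\Delta_1$ and $\Delta_2$ are independent.

Put $F=\langle\Delta_1,\Delta_2\rangle^2$ and $H=\frac12(|\Delta_1|^2+|\Delta_2|^2)$. By the mean value theorem, the square in the last display is at least $\frac14Fe^{-H}$. Hence
\[
\E[Fe^{-H}]\le2^{5+d/2}\kappa .
\]
Each $\Delta_i$ is the difference of $T_i-V_i'$ and $T_i-V_i$, and both of these have law $\mathcal N(0,t_iI)$. So $\E H^3$ is bounded in terms of $d$. Since $F\le H^2$,
\[
4\tr(E_1E_2)=\E F\le e^L\,\E[Fe^{-H}]+\frac{\E H^3}L .
\]
This proves the lemma. \hfill\QED

\end{document}
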